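# A characterization of sets of critical values, and Yomdin's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ and every real $s>1$ we characterize the compact sets that are sets of critical values of $C^s$ functions on $\mathbb R^n$ with compactly supported derivative. They are exactly the sets that carry a certain majorizing measure. The same criterion describes the rank-zero critical values of maps into $\mathbb R^m$. This settles a conjecture of Yomdin from 1982, which proposed a criterion in terms of the lengths of the complementary intervals. His condition is necessary, but it is not sufficient in any dimension $n\ge2$.

## 1. Introduction

Fix integers $n\ge2$, $m\ge1$ and a real number $s>1$. Write $s=k+\alpha$ with $k\in\mathbb N$ and $0<\alpha\le1$. Let $C^{k,\alpha}$ be the class of $C^k$ maps whose $k$-th derivative is locally $\alpha$-Hölder. The symbol $C^s$ has its usual meaning for integer $s$, and means $C^{k,\alpha}$ otherwise. Thus $C^s\subset C^{k,\alpha}$.

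For a map $f$ from an open subset of $\mathbb R^n$ to $\mathbb R^m$ put
$$Z(f)=\{x:Df(x)=0\},\qquad CV(f)=f(Z(f)).$$
For $m=1$, $CV(f)$ is the full set of critical values. By the Morse–Sard theorem [13, 14] it is Lebesgue null if $s\ge n$. We determine which sets occur.

### Previous results

A *gap* of a compact set $K\subset\mathbb R$ is a bounded component of its complement.

**Conjecture** (Yomdin [16]; see Bates–Norton [6]; we follow the formulation in [1]). *Let $s\ge n$. A compact set $K\subset\mathbb R$ equals $CV(f)$ for some $f\in C^s(\mathbb R^n,\mathbb R)$ with compactly supported derivative if and only if*
$$|K|=0\quad\text{and}\quad\sum_{G\text{ gap of }K}|G|^{n/s}<\infty.\tag{1.1}$$

The case of one variable is a theorem of Yomdin and of Bates and Norton [6, 16]. For $n\ge2$ the best results we know of are the following.

* Federer [8, 3.4.3] proved that $\mathcal H^{n/s}(CV(f))=0$ for integer $s$. See [10, 12] for Hölder and Sobolev versions.
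* Yomdin [17] proved that the values taken on a compact part of $Z(f)$ can be covered by $O(h^{-n/s})$ balls of radius $h$.
* Ainouline [1] proved, for $m=1$ and $s\ge n$, that $CV(f)$ is a *countable union* of sets satisfying (1.1). He also proved a converse with an arbitrarily small loss of smoothness. A countable decomposition does not bound the gap sum, since every countable set admits one.

There is related work on maps defined on subsets of Euclidean space. Balka and Keleti [4] characterized Hölder images of compact subsets of the line. Badger and Schul [3] used cube packings to give a sufficient condition for being a Lipschitz image of a compact subset of $\mathbb R^n$.

Altaf and Csörnyei [2] studied non-contracting embeddings into $\mathbb R^n$ by isoperimetric methods. They found that $\int_0^1\omega(r)^{-1/n}dr=\infty$ is the criterion for all real functions with modulus of continuity $\omega$ on subsets of $\mathbb R^n$ to have null image. An isoperimetric obstruction of the kind used here, and the form of the integral test in Theorem 4(ii), thus appear already in their work. In general, however, a $C^s$ map satisfies $|f(x)-f(y)|\le C|x-y|^s$ only on each of countably many pieces of $Z(f)$.

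### New results

Give $\mathbb R^m$ the maximum norm, and let $Q(t,h)$ be the closed ball with centre $t$ and radius $h$. For a finite Borel measure $\mu$ on $\mathbb R^m$ put
$$P_\mu(t)=\int_0^1\mu\big(Q(t,r^s)\big)^{-1/n}\,dr .$$

Let $K\subset\mathbb R^m$ be nonempty and compact, and fix any half-open cube $I_0\supset K$ with sides parallel to the axes. Let $\mathcal D_j$ be the partition of $I_0$ into $4^{jm}$ equal half-open cubes. Put $h_j=4^{-j}$, $r_j=h_j^{1/s}$, and
$$W(K)=\sup_\nu\ \sum_{j\ge0}r_j\sum_{I\in\mathcal D_j}\nu(I)^{1-1/n},$$
where $\nu$ ranges over the Borel probability measures on $K$. The recursion (5.1) below computes $W(K)$ without reference to measures.

**Theorem 1.** *For a nonempty compact $K\subset\mathbb R^m$ the following are equivalent.*

* **(a)** *There are an open $\Omega\subset\mathbb R^n$, a map $f\in C^{k,\alpha}(\Omega,\mathbb R^m)$ and a compact $E\subset Z(f)$ with $K\subset f(E)$.*
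* **(b)** *There is a probability measure $\mu$ on $K$ with $\sup_{t\in K}P_\mu(t)<\infty$.*
* **(c)** *$W(K)<\infty$.*
* **(d)** *$K=CV(f)$ for some $f\in C^s(\mathbb R^n,\mathbb R^m)$ that is constant outside a compact set.*

*In (d) the constant can be any prescribed point of $K$.*

Call such a set *$(n,s)$-critical*. Condition (a) includes maps on closed $n$-manifolds, as one sees by using finitely many charts. Condition (b) says that $K$, with the metric $|t-t'|^{1/s}$, has a majorizing measure for the Young function $x^n$ in the sense of Fernique and Talagrand [15].

**Corollary 2.** *Let $N(K,h)$ be the least number of balls of radius $h$ that cover $K$. Then*
$$\int_0^1N(K,r^s)^{1/n}dr<\infty\ \Longrightarrow\ K\text{ is }(n,s)\text{-critical}\ \Longrightarrow\ \int_0^1N(K,r^s)\,r^{n-1}dr<\infty .$$

The first implication is of the same type as the criterion of [3]. The second improves Yomdin's bound $N(K,r^s)=O(r^{-n})$.

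**Theorem 3.** *Let $m=1$ and $s\ge n\ge2$.*

**(i)** *Every $(n,s)$-critical set satisfies (1.1).*

*Now let $g_1\ge g_2\ge\dots>0$ be summable, and put $\Lambda=\sum_{l\ge0}2^{l/n}g_{2^l}^{1/s}$. Consider the compact null sets whose gap lengths are $(g_i)$.*

**(ii)** *If $\Lambda=\infty$, at least one of them is not $(n,s)$-critical.*

**(iii)** *If $s>n$ and $\Lambda<\infty$, all of them are $(n,s)$-critical.*

**(iv)** *If $s>n$ and $\sum g_i^{n/s}<\infty$, at least one of them is $(n,s)$-critical.*

For $g_i=(i\log^2(i+1))^{-s/n}$ we have $\sum g_i^{n/s}<\infty$, while $\Lambda$ is comparable to $\sum_l(l+1)^{-2/n}=\infty$. Hence **the "only if" half of the conjecture is true, and the "if" half is false, for all $s\ge n\ge2$.** For $s>n$, parts (ii) and (iv) show that no condition on the gap lengths alone characterizes critical sets among compact null sets.

We also treat noncompact domains without any loss of smoothness.

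**Theorem 4.** **(i)** *A set $A\subset\mathbb R^m$ is contained in $CV(f)$ for some $f\in C^s(\mathbb R^n,\mathbb R^m)$ if and only if there is a finite measure $\mu$ with $P_\mu(t)<\infty$ for all $t\in A$.*

**(ii)** *Let $\varphi:(0,1]\to(0,\infty)$ be nondecreasing, with $\varphi(0+)=0$ and $\varphi(h)/h^m$ nonincreasing. The Hausdorff measure $\mathcal H^\varphi(CV(f))$ vanishes for every $f\in C^s(\mathbb R^n,\mathbb R^m)$ if and only if*
$$\int_0^1\varphi(r^s)^{-1/n}dr=\infty .$$

For example, the critical values of a $C^n$ function on $\mathbb R^n$ are null for the gauge $h\log^n(1/h)$, and the exponent $n$ cannot be increased.

### Method

We adapt the scheme by which Duda and Zajíček [7] characterized the curves that have a $C^2$ parametrization. They cut the curve at an intrinsic scale and show that a piece of length $V$ uses a parameter interval of length at least $c\sqrt V$. Summing over the pieces bounds a fractional variation. Conversely, they give each piece an interval of length $\sqrt{V/\eta}$, with $\eta\to0$ slowly, and glue.

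Here the resource is volume, and $W$ replaces their variation. In dimension $n\ge2$ the costs no longer simply add. Changing $f$ by $r^s$ around a region of volume $V$ requires a collar of volume about $rV^{1-1/n}$, whereas the sum in (1.1) charges only $r^n$. Our intrinsic scale is of the kind used by Fefferman and Phong [9]. Nested plateaus as in Section 5 appear in the constructions of Kaufman [11] and Bates [5].

## 2. Conventions

The letters $C,c$ denote positive constants independent of the running scales, cubes and points. Balls $B(x,r)\subset\mathbb R^n$ are closed and Euclidean. A symmetric $j$-linear map $T$ has norm $\|T\|=\max_{|v|=1}|T(v,\dots,v)|$, and $[\,\cdot\,]_\alpha$ is the Hölder seminorm.

If $\psi\ge0$ is nonincreasing and $\lambda\ge1$, then
$$\int_0^{\lambda a}\psi\le\lambda\int_0^a\psi.\tag{2.1}$$
So replacing $Q(t,r^s)$ by $Q(t,cr^s)$ changes $P_\mu$ by at most a constant factor. This has two consequences.

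First, (b) is invariant under translations and dilations of $K$, as are (a) and (d). We may therefore take $I_0=[0,1)^m$.

Second, to verify (b) it is enough to find any finite measure on $\mathbb R^m$ with $\sup_KP_\mu<\infty$. Indeed, a Borel nearest-point map $\pi:\mathbb R^m\to K$ satisfies $\pi_*\mu(Q(t,2h))\ge\mu(Q(t,h))$ for $t\in K$, and we can normalize $\pi_*\mu$.

Besides textbook results, we use only the following theorem.

**Polynomial Sard theorem** (Yomdin [17]; see also [18]). *If $\Pi$ is a real polynomial of degree at most $k$ on $\mathbb R^n$, $B$ is a ball of radius $r$, and $\gamma>0$, then $\{\Pi(x):x\in B,\ |\nabla\Pi(x)|\le\gamma\}$ can be covered by $C(n,k)$ intervals of length $\gamma r$.*

The implication (d)⇒(a) is immediate. We prove (a)⇒(b)⇒(c)⇒(d).

## 3. Proof that (a) implies (b)

We shall attach a scale $\rho(x)$ to each point $x$. Proposition 5 controls the part of the integral $P_\mu(f(x))$ above this scale. Lemma 6 controls the part below it.

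**Proposition 5.** *Let $f:\mathbb R^n\to I_0=[0,1)^m$ be $C^1$. Let $\rho:\mathbb R^n\to[0,\infty)$ be $1$-Lipschitz, and suppose that $\rho(x)\ge|x|-1$ and $\|Df(x)\|\le L\rho(x)^{s-1}$ for all $x$. Then there are a probability measure $\mu_0$ and a constant $C$ such that*
$$\int_{4\rho(x)}^1\mu_0\big(Q(f(x),r^s)\big)^{-1/n}dr\le C\qquad\text{whenever }4\rho(x)<1 .$$

*Proof.* For $I\in\mathcal D_j$ define
$$u_I=\exp\Big(-\frac{\operatorname{dist}(f,I)+\rho^s}{h_j}\Big),\qquad V_I=\int_{\mathbb R^n}u_I^2,\qquad \sigma_I=\int_{\mathbb R^n}\Big(\frac{\rho}{r_j}\Big)^{s-1}u_I .$$
The lower bound on $\rho$ makes $V_I$ and $\sigma_I$ finite and positive.

*Step 1: the Sobolev inequality.* The function $u_I$ is locally Lipschitz and integrable, and $|\nabla u_I|\le(L+s)\rho^{s-1}u_I/h_j$ almost everywhere. So $u_I\in W^{1,1}(\mathbb R^n)$ and $r_j\int|\nabla u_I|\le C\sigma_I$. Since $u_I\le1$ and $n/(n-1)\le2$, the inequality $\|u\|_{n/(n-1)}\le C\|\nabla u\|_1$ gives
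$$r_jV_I^{1-1/n}\le C\sigma_I.\tag{3.1}$$

*Step 2: summing over subcubes.* Put
$$T_I=\sum_{l>j}\ \sum_{J\in\mathcal D_l,\ J\subset I}\sigma_J,\qquad S_I=\sigma_I+T_I .$$
Thus $T_I$ is the sum of $S_J$ over the children $J$ of $I$.

If $J\in\mathcal D_l$, $J\subset I$ and $l>j$, then $u_J\le u_I^4$, and hence $u_J\le u_I^2u_J^{1/2}$. Summing the exponential over the grid gives
$$\sum_{J\in\mathcal D_l}u_J^{1/2}\le C\exp\big(-\tfrac12(\rho/r_l)^s\big).$$
Since $s>1$ and the $r_l$ form a geometric sequence, the sum $\sum_l(\rho/r_l)^{s-1}\exp(-\frac12(\rho/r_l)^s)$ is bounded uniformly in $\rho\ge0$. Therefore
$$T_I\le CV_I.\tag{3.2}$$
In particular every $S_I$ is finite.

*Step 3: occupied cubes.* Call $I\in\mathcal D_j$ *occupied* if there is an $x$ with $f(x)\in I$ and $\rho(x)\le r_j$. On $B(x,r_j)$ we then have $\rho\le2r_j$ and $|f-f(x)|\le2^{s-1}Lh_j$, so $u_I\ge c$ there. Hence $V_I\ge cr_j^n$.

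By (3.1), $\sigma_I\ge cr_j^n$, which we write as $r_j\sigma_I^{1-1/n}\le C\sigma_I$. By (3.1) and (3.2), also $r_jT_I^{1-1/n}\le C\sigma_I$. Adding these gives $r_jS_I^{1-1/n}\le C\sigma_I$. By concavity, every occupied $I\in\mathcal D_j$ satisfies
$$S_I^{1/n}-T_I^{1/n}\ge\frac{\sigma_I}{nS_I^{1-1/n}}\ge c\,r_j.\tag{3.3}$$

*Step 4: the measure.* Set $p(I_0)=1$, and $p(J)=p(I)S_J/T_I$ when $J$ is a child of $I$. These numbers define a probability measure on the infinite decreasing chains of cubes. Let $\mu_0$ be its image under the map sending a chain to its limit point. Then $\mu_0(\overline I)\ge p(I)$.

Given $x$, let $I_j\in\mathcal D_j$ contain $f(x)$, and put $Y_j=(S_{I_j}/p(I_j))^{1/n}$. By the definition of $p$, we have $Y_{j+1}=(T_{I_j}/p(I_j))^{1/n}$. If $r_j\ge\rho(x)$, then $I_j$ is occupied, and (3.3) gives $Y_j-Y_{j+1}\ge c\,r_jp(I_j)^{-1/n}$. Telescoping,
$$\sum_{j:\ r_j\ge\rho(x)}r_j\,p(I_j)^{-1/n}\le CS_{I_0}^{1/n}.\tag{3.4}$$

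If $4\rho(x)<r\le1$, choose $j\ge1$ with $r_j<r\le r_{j-1}$. Since $r_{j-1}<4r_j$, we have $r_j>\rho(x)$. Also $Q(f(x),r^s)\supset\overline{I_j}$. So the integral in the statement is at most four times the sum in (3.4). ∎

**Lemma 6.** *Put $\eta=1/k$. There are $c_0\in(0,\frac12)$ and $C$, depending only on $n,m,s$, with the following property. Let $F\in C^{k,\alpha}(\mathbb R^n,\mathbb R^m)$ satisfy*
$$[D^kF]_\alpha\le1,\qquad\max_{1\le j\le k}\|D^jF(0)\|=1 .$$
*Then for $0<r\le1$ the set $F(Z(F)\cap B(0,c_0))$ can be covered by at most $Cr^{\eta-n}$ balls of radius $r^s$.*

*Proof.* By Taylor's formula the derivatives of $F$ of orders $1,\dots,k$ are bounded by $C$ on $B(0,1)$. There are $j\in\{1,\dots,k\}$, a unit vector $v$ and a component $F_a$ with $|\partial_v^jF_a(0)|=1$. For $c_0$ small enough, $|\partial_v^jF_a|\ge\frac12$ on $B(0,2c_0)$. If $j=1$, this ball misses $Z(F)$ and there is nothing to prove.

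Suppose that $d=j-1\ge1$. Then $G=\partial_vF_a$ is $C$-Lipschitz on $B(0,1)$ and vanishes on $Z(F)$. Take a grid of cubes of diameter $c_0r$. Those that meet $Z(F)\cap B(0,c_0)$ lie in
$$X=\{x\in B(0,2c_0):|G(x)|\le Cr\}.$$

Suppose a line parallel to $v$ meets $X$ in a set of length $\lambda>0$. That set contains $d+1$ points at mutual distances at least $\lambda/(2d)$. The divided difference of $G$ at these points has modulus at most $Cr\lambda^{-d}$. By the mean value theorem for divided differences, its modulus is at least $1/(2\,d!)$. Thus $\lambda\le Cr^{1/d}\le Cr^\eta$. By Fubini's theorem $|X|\le Cr^\eta$, so at most $Cr^{\eta-n}$ grid cubes meet $Z(F)\cap B(0,c_0)$.

On each of these cubes, the Taylor polynomial $\Pi$ of $F$ of degree $k$ at the centre satisfies $|F-\Pi|\le Cr^s$ and $\|DF-D\Pi\|\le Cr^{s-1}$. Apply the polynomial Sard theorem to each component of $\Pi$, with $\gamma=Cr^{s-1}$. It shows that the values of $F$ at the points of $Z(F)$ in this cube lie in $C$ balls of radius $r^s$. ∎

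*Proof of (a)⇒(b).* Multiply $f$ by a cutoff in $C_c^\infty(\Omega)$ that equals $1$ near $E$, and extend by zero. After dilating the domain, and dilating and translating the target, we may assume that
$$E\subset B(0,1),\qquad f(\mathbb R^n)\subset[0,1)^m,\qquad[D^kf]_\alpha\le1 .$$
Define
$$\rho_0(x)=\max_{1\le j\le k}\|D^jf(x)\|^{1/(s-j)},\qquad\rho(x)=\max\Big\{|x|-1,\ \inf_y\big(\rho_0(y)+|x-y|\big)\Big\}.$$
The function $\rho_0$ is bounded, and $\rho$ is nonnegative and $1$-Lipschitz. Taylor's formula for $Df$ at $y$ gives
$$\|Df(x)\|\le C\sum_{j=1}^k\rho_0(y)^{s-j}|x-y|^{j-1}+C|x-y|^{s-1}\le C\big(\rho_0(y)+|x-y|\big)^{s-1}.$$
Hence $\|Df\|\le C\rho^{s-1}$, and Proposition 5 provides a measure $\mu_0$. If $x\in E$ and $\rho_0(x)=0$, then $\rho(x)=0$, so $P_{\mu_0}(f(x))\le C$.

By the $5r$-covering theorem, the rest of $E$ is covered by countably many balls $B_i=B(x_i,c_0\ell_i)$, $i\ge1$. Here $x_i\in E$, $\ell_i=\rho_0(x_i)>0$, and the balls $B(x_i,c_0\ell_i/5)$ are disjoint. They lie in a bounded set, so $\sum\ell_i^n<\infty$.

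Apply Lemma 6 to $y\mapsto\ell_i^{-s}f(x_i+\ell_iy)$. For each $l\ge0$ we obtain at most $C2^{l(n-\eta)}$ balls of radius $(2^{-l}\ell_i)^s$ that cover $f(E\cap B_i)$. Put mass $\ell_i^n2^{-l(n-\eta/2)}$ at each of their centres, and let $\mu_i$ be the sum of these point masses over all $l$. Then $\mu_i(\mathbb R^m)\le C\ell_i^n$. For $x\in E\cap B_i$,
$$\int_0^{2\ell_i}\mu_i\big(Q(f(x),r^s)\big)^{-1/n}dr\le\sum_{l\ge0}2^{-l}\ell_i\big(\ell_i^n2^{-l(n-\eta/2)}\big)^{-1/n}=\sum_{l\ge0}2^{-l\eta/(2n)} .$$
By (2.1), the integral over $(0,8\ell_i)$ is also bounded by a constant. Since $\rho(x)\le2\ell_i$, Proposition 5 handles the remaining values of $r$.

So the finite measure $\mu=\mu_0+\sum_{i\ge1}\mu_i$ satisfies $\sup_{f(E)}P_\mu<\infty$. By Section 2, (b) follows. ∎

## 4. Proof that (b) implies (c)

Let $\mathcal K_j$ be the set of cubes in $\mathcal D_j$ that meet $K$. For $I\in\mathcal D_j$, let $I^*$ be the union of the at most $3^m$ cubes of $\mathcal D_j$ whose closures meet $\overline I$.

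Let $\mu$ be as in (b). If $t\in K\cap I$ and $r\le r_j$, then $\mu(Q(t,r^s))\le\mu(I^*)$. In particular $\mu(I^*)>0$ for $I\in\mathcal K_j$. For a probability measure $\nu$ on $K$ put
$$a_j(\nu)=\sum_{I\in\mathcal K_j}\nu(I)^{1-1/n},\qquad b_j(\nu)=\sum_{I\in\mathcal K_j}\nu(I)\mu(I^*)^{-1/n}.$$
Splitting the integral $P_\mu$ at the points $r_j$ gives
$$\sum_jr_jb_j(\nu)\le C\int P_\mu\,d\nu\le C\sup_KP_\mu.\tag{4.1}$$
By Hölder's inequality and the subadditivity of $x^{1-1/n}$,
$$a_j(\nu)\le b_j(\nu)^{1-1/n}\Big(\sum_{I\in\mathcal K_j}\mu(I^*)^{1-1/n}\Big)^{1/n}\le b_j(\nu)^{1-1/n}\big(3^ma_j(\mu)\big)^{1/n}.$$
Taking $\nu=\mu$ gives $a_j(\mu)\le Cb_j(\mu)$. Hence $a_j(\nu)\le C(b_j(\nu)+b_j(\mu))$ for every $\nu$. Now (4.1) gives $W(K)<\infty$. ∎

## 5. Proof that (c) implies (d)

### 5.1. Two lemmas

The first lemma divides a set into separated pieces of prescribed volumes. It assumes nothing about the shape of the set, so it can be iterated.

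**Lemma 7.** *Let $w,L_1,\dots,L_b>0$ and $L\ge bw+(\sum_iL_i^n)^{1/n}$. Every compact $A\subset\mathbb R^n$ with $|A|\ge L^n$ contains compact sets $A_1,\dots,A_b$, at mutual distances at least $w$, with $|A_i|=L_i^n$.*

*Proof.* Put $M=L-w$. By averaging over $y\in[0,L]^n$, some set
$$A'=A\cap\big(y+[0,M]^n+L\mathbb Z^n\big)$$
has measure at least $(M/L)^n|A|\ge M^n$. It lies in finitely many cubes of side $M$ at mutual distances at least $w$.

On each of these cubes let $\xi(x)$ be the first coordinate of $x$ plus a constant. Choose the constants so that the images of different cubes are more than $w$ apart. The function $\Phi(\tau)=|\{x\in A':\xi(x)\le\tau\}|$ is continuous, and increases by at most $wM^{n-1}$ across any interval of length $w$. Moreover
$$\sum_iL_i^n\le\big(M-(b-1)w\big)^n\le M^n-(b-1)wM^{n-1}.$$
So we can choose compact intervals $H_1,\dots,H_b$ from left to right, separated by gaps of length $w$, such that $\Phi$ increases by $L_i^n$ across $H_i$.

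Put $A_i=A'\cap\xi^{-1}(H_i)$. Two points from different sets $A_i$ either lie in different cubes, or have first coordinates differing by at least $w$. ∎

The second lemma prevents unwanted critical values.

**Lemma 8.** *For every nonempty compact $A\subset\mathbb R^n$ and every $\delta>0$ there is a smooth $\chi:\mathbb R^n\to[0,1]$ such that:*

* *$\chi=1$ on $A$, and $\chi$ is supported in the closed $\delta$-neighbourhood of $A$;*
* *$\|D^i\chi\|\le C(n,i)\delta^{-i}$ for all $i$;*
* *$\nabla\chi\ne0$ where $0<\chi<1$, and all derivatives of positive order vanish elsewhere.*

*Proof.* Fix a nonnegative $\theta\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. For $F\subset\mathbb Z^n$ put $\theta_F=\sum_{z\in F}\theta(\cdot-z)$. Only finitely many different functions $\theta_F$ occur on a bounded neighbourhood of $[0,1]^n$. By Sard's theorem and translation invariance, the critical values of all the $\theta_F$ together form a compact null set.

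Fix a nondegenerate interval $[a,b]\subset(0,1)$ disjoint from this set. Fix a smooth $\psi$ that equals $0$ on $(-\infty,a]$, equals $1$ on $[b,\infty)$, and has $\psi'>0$ on $(a,b)$.

By scaling we may assume that $\delta=2\sqrt n$. Let $F$ consist of those $z$ for which $z+[-1,1]^n$ meets $A$. Then $\chi=\psi\circ\theta_F$ has the stated properties. ∎

### 5.2. Enlarging the weights

For a sequence $w=(w_j)$ of nonnegative numbers and $I\in\mathcal K_j$, put
$$R_w(I)=\sup_\nu\sum_{l\ge j}w_l\sum_{J\in\mathcal K_l}\nu(J)^{1-1/n},$$
where $\nu$ ranges over the probability measures on $K\cap I$. Such measures are exactly the convex combinations $\sum p_J\nu_J$ of probability measures on the sets $K\cap J$, where $J\in\mathcal K_{j+1}$ and $J\subset I$. Maximizing first over the $\nu_J$, and then over the $p_J$ by Hölder's inequality, gives
$$R_w(I)=w_j+\Big(\sum_{J\in\mathcal K_{j+1},\ J\subset I}R_w(J)^n\Big)^{1/n}.\tag{5.1}$$

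Let $R$ correspond to the weights $r_j$, and $R_N$ to the weights $r_j\mathbf 1_{j<N}$. Then $R_N=0$ on $\mathcal K_N$. Interchanging two suprema shows that $R_N(I_0)\uparrow R(I_0)=W(K)$, which is finite by (c).

Let $\tau_N$ be the value of $R_w(I_0)$ for the weights $r_j\mathbf 1_{j\ge N}$. By (5.1), $\tau_N^n=\sum_{I\in\mathcal K_N}R(I)^n$. The binomial formula gives
$$(r+x^{1/n})^n-(r+y^{1/n})^n\ge x-y\qquad(x\ge y\ge0,\ r\ge0).$$
Using this in (5.1) at the generations $0,\dots,N-1$, we obtain
$$\tau_N^n\le R(I_0)^n-R_N(I_0)^n\longrightarrow0 .$$

Choose a strictly increasing sequence of indices $(e_i)$ with $\sum_i\tau_{e_i}<\infty$. Choose $\varepsilon>0$ with $q=(1+\varepsilon)4^{-1/s}<1$. From now on let
$$\lambda_j=1+\varepsilon\,\#\{i:e_i\le j\},\qquad w_j=\lambda_jr_j .$$
Then
$$\lambda_j\to\infty,\qquad w_{j+1}\le qw_j,\qquad R_w(I_0)\le W(K)+\varepsilon\sum_i\tau_{e_i}<\infty .$$

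### 5.3. The construction

Put $L_I=4^mR_w(I)$ and $A_{I_0}=[0,L_{I_0}]^n$. A cube has at most $4^m$ children. So (5.1) and Lemma 7 give, by induction, compact sets $A_I$ with $|A_I|=L_I^n>0$ for all $I\in\bigcup_j\mathcal K_j$. The sets belonging to the children of $I\in\mathcal K_j$ lie in $A_I$ and are at mutual distances at least $w_j$.

Let $\chi_{I_0}\equiv1$. For $I\in\mathcal K_j$ with $j\ge1$, denote the parent of $I$ by $\hat I$. Obtain $\chi_I$ by applying Lemma 8 to the closed $(w_j/3)$-neighbourhood of $A_I$, with
$$\delta=(w_{j-1}-w_j)/3\ge(1-q)w_{j-1}/3 .$$
Then $\chi_I$ is supported within distance $w_{j-1}/3$ of $A_I$. Consequently $\chi_{\hat I}=1$ on the support of $\chi_I$, and the cutoffs of siblings have disjoint supports. This gives the following property.

$(*)$ For each $x$, the cubes $I$ with $\chi_I(x)>0$ form a finite or infinite chain $I_0\supset I_1\supset\cdots$, with $I_j\in\mathcal K_j$. We have $\chi_I(x)=1$ for every member of the chain, except possibly the last.

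Choose any points $t_I\in K\cap I$, and define
$$f=t_{I_0}+\sum_{j\ge1}f_j,\qquad f_j=\sum_{I\in\mathcal K_j}(t_I-t_{\hat I})\chi_I .$$
Outside a compact set, $f=t_{I_0}$.

*Smoothness.* Since $|t_I-t_{\hat I}|\le h_{j-1}$, for every $i\ge0$ we have
$$\|D^if_j\|_\infty\le C_ih_{j-1}w_{j-1}^{-i}=C_i\lambda_{j-1}^{-s}w_{j-1}^{s-i}.\tag{5.2}$$
So the series converges uniformly together with its derivatives of order at most $k$. By $(*)$ and Lemma 8, at each point at most one $f_j$ has a nonzero derivative of positive order.

Suppose $s$ is an integer. Then $\|D^sf_j\|_\infty\to0$ by (5.2), and at each point at most one $D^sf_j$ is nonzero. Hence $\sum_jD^sf_j$ converges uniformly, and $f\in C^s$.

Suppose $s$ is not an integer. Then (5.2), with $i=k$ and $i=k+1$, gives
$$\|D^kf_j(x)-D^kf_j(y)\|\le C\min\big(w_{j-1}^\alpha,\ w_{j-1}^{\alpha-1}|x-y|\big)\le C|x-y|^\alpha .$$
For given $x,y$ the left side is nonzero for at most two values of $j$. So again $f\in C^s$.

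*Critical values.* If the chain at $x$ is finite and ends at $I\ne I_0$, then
$$f(x)=t_{\hat I}+(t_I-t_{\hat I})\chi_I(x),\qquad Df(x)=(t_I-t_{\hat I})\otimes\nabla\chi_I(x).$$
Thus $Df(x)=0$ forces $\chi_I(x)=1$ or $t_I=t_{\hat I}$. In either case $f(x)=t_I\in K$. If the chain is just $I_0$, then $f(x)=t_{I_0}\in K$. If it is infinite, then $Df(x)=0$ and $f(x)=\lim t_{I_j}\in K$. Hence $CV(f)\subset K$.

Conversely, let $t\in K$, and let $I_j\in\mathcal K_j$ contain $t$. The nonempty compact sets $A_{I_j}$ decrease, so they have a common point $x$. The chain at $x$ is $(I_j)$, so $Df(x)=0$ and $f(x)=t$.

Thus $CV(f)=K$, and Theorem 1 is proved. ∎

## 6. Covering numbers and gaps

*Proof of Corollary 2.* Let $N_j=\#\mathcal K_j$, which is comparable to $N(K,h_j)$. By (5.1), $R(I)^n\ge r_j^n+\sum_JR(J)^n$ for $I\in\mathcal K_j$, the sum being over its children in $\mathcal K_{j+1}$. By Hölder's inequality, $a_j(\nu)\le N_j^{1/n}$. Therefore
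$$\Big(\sum_jN_jr_j^n\Big)^{1/n}\le W(K)\le\sum_jr_jN_j^{1/n}.\tag{6.1}$$
The two series converge exactly when the corresponding integrals do. ∎

*Proof of Theorem 3.* By scaling we may assume that all the sets lie in $[0,1)$ and that $\sum g_i<1$.

**(i)** Since $s\ge n$, (6.1) gives $|K|\le N_jh_j\le N_jr_j^n\to0$. The left endpoints of the gaps of length at least $h_j$ lie in different members of $\mathcal K_j$. Hence
$$\sum_G|G|^{n/s}\le\sum_{j\ge1}N_jh_{j-1}^{n/s}\le4^{n/s}W(K)^n<\infty .$$

**(ii)** Regard the positive integers as a binary tree in which $i$ has children $2i$ and $2i+1$. Let $d_i$ be the sum of $g_{i'}$ over $i$ and all its descendants. Start with $F_1=[0,d_1]$. From $F_i$ remove an open interval of length $g_i$, leaving closed intervals $F_{2i}$ and $F_{2i+1}$ of lengths $d_{2i}$ and $d_{2i+1}$. The Cantor set
$$K=\bigcap_{l\ge0}\ \bigcup_{2^l\le i<2^{l+1}}F_i$$
is null and has gap lengths $(g_i)$.

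Let $\nu$ be the measure on $K$ that gives mass $2^{-l}$ to each interval of stage $l$. These intervals are separated by gaps of length at least $g_{2^l}$. So if $h_j\le g_{2^l}$, then $\nu(I)\le2^{-l}$ for all $I\in\mathcal D_j$, and $a_j(\nu)\ge2^{l/n}$. Since a finite geometric sum is comparable to its largest term,
$$W(K)\ge c\sum_jr_j\sum_{l:\ g_{2^l}\ge h_j}2^{l/n}=c\sum_l2^{l/n}\sum_{j:\ h_j\le g_{2^l}}r_j\ge c\Lambda=\infty .$$

**(iii)** All but at most two members of $\mathcal K_j$ lie in the convex hull of $K$. As $K$ is null, almost every point of these intervals lies in a gap, within $h_j$ of one of its endpoints. Thus $(N_j-2)h_j\le\sum_i\min(g_i,2h_j)$, and so
$$N_j\le2+2\sum_l2^l\min(1,g_{2^l}/h_j).$$
By (6.1) and the subadditivity of $x^{1/n}$,
$$W(K)\le C+C\sum_l2^{l/n}\sum_jh_j^{1/s}\min(1,g_{2^l}/h_j)^{1/n}.$$
Since $1/s<1/n$, the inner sum is at most $Cg_{2^l}^{1/s}$. Hence $W(K)\le C+C\Lambda<\infty$.

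**(iv)** Put
$$t_i=\sum_{l\ge i}g_l,\qquad K=\{0\}\cup\{t_i:i\ge1\},\qquad\mu=\delta_0+\sum_ig_i^{n/s}\delta_{t_i}.$$
Then $P_\mu(0)\le1$. Fix $i$ and put $a=g_i^{1/s}$. We have $\mu(Q(t_i,h))\ge a^n$ for all $h$, and $\mu(Q(t_i,h))\ge1$ for $h\ge t_i$.

If $h<t_i$, the indices $l\ge i$ with $t_l\ge t_i-h$ satisfy $\sum g_l>h$. For these indices $g_l^{n/s}\ge a^{n-s}g_l$, so $\mu(Q(t_i,h))\ge a^{n-s}h$. Therefore
$$P_\mu(t_i)\le2+\int_a^\infty(a^{n-s}r^s)^{-1/n}dr=2+\frac n{s-n}.$$
So (b) holds. ∎

**Example.** For $s=n$ there is a simple countable counterexample to the conjecture:
$$K=\{0\}\cup\{1/\log i:\ i\ge3\}.$$
It satisfies (1.1). For $j\ge1$, consecutive points with $i\ge4^j$ are less than $h_j$ apart. Hence $N_jr_j^n=N_jh_j\ge1/(j\log4)$, and $W(K)=\infty$ by (6.1). In particular, no $C^2$ function on a closed surface has all the numbers $1/\log i$ among its critical values.

## 7. Proof of Theorem 4

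**(i)** If $Z(f)\neq\emptyset$, write it as a union of nonempty compact sets $E_i$, $i\ge1$. Theorem 1 gives a probability measure $\mu_i$ with $P_{\mu_i}$ bounded on $f(E_i)$. Then $\mu=\sum2^{-i}\mu_i$ has $P_\mu<\infty$ on $CV(f)$.

Conversely, suppose $P_\mu<\infty$ on $A$. Adding $\delta_0$ to $\mu$, we may assume that $P_\mu(0)\le1$. The function $t\mapsto\mu(Q(t,h))$ is upper semicontinuous, so $P_\mu$ is lower semicontinuous by Fatou's lemma. Hence the sets
$$K_i=\{t:|t|\le i,\ P_\mu(t)\le i\},\qquad i\ge1,$$
are compact, contain $0$, and cover $A$.

By Section 2 and Theorem 1, $K_i=CV(F_i)$ for some compactly supported $F_i\in C^s(\mathbb R^n,\mathbb R^m)$. Translate the $F_i$ so that their supports lie in disjoint balls tending to infinity. Their sum is the required map.

**(ii)** Suppose the integral diverges. Given $f$, take $\mu$ from (i) for $A=CV(f)$. Finiteness of $P_\mu(t)$ forces
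$$\limsup_{h\to0}\frac{\mu(Q(t,h))}{\varphi(h)}=\infty\qquad(t\in CV(f)).$$
Fix $M>0$ and a small $\delta>0$. The $5r$-covering theorem gives disjoint balls $Q(t_i,\delta_i)$, with $\delta_i<\delta$ and $\mu(Q(t_i,\delta_i))\ge M\varphi(\delta_i)$, whose fivefold dilates cover $CV(f)$. These dilates have diameters $10\delta_i$, and
$$\sum_i\varphi(10\delta_i)\le10^m\mu(\mathbb R^m)/M .$$
Letting $\delta\to0$ and $M\to\infty$ gives $\mathcal H^\varphi(CV(f))=0$.

Now suppose the integral converges, and normalize $\varphi(1)=1$. Let $M_j$ be the largest power of $2$ not exceeding $1/\varphi(h_j)$. The assumptions on $\varphi$ imply that $M_{j+1}/M_j$ is an integer between $1$ and $4^m$.

Starting from $[0,1]^m$, keep $M_{j+1}/M_j$ of the $4^m$ closed children of each cube kept at stage $j$. Let $K$ be the limit set, and let $\mu$ be the probability measure obtained by dividing mass equally at each stage. For $t\in K$,
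$$\varphi(h_j)\le1/M_j\le\mu(Q(t,h_j))\le4^m/M_j\le2\cdot4^m\varphi(h_j).$$
So $\mu(Q(t,h))$ is comparable to $\varphi(h)$, uniformly for $t\in K$ and $0<h\le1$. The lower bound gives (b), so $K=CV(f)$ for some $f\in C^s(\mathbb R^n,\mathbb R^m)$. The upper bound gives $\mathcal H^\varphi(K)>0$ by the mass distribution principle. ∎
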